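\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\SC}{\operatorname{SC}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ot}{\tilde{O}}

\title{A Fully Dynamic Laplacian Solver with\\ Subpolynomial Update and Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dynamic Laplacian solver gives access to an approximate solution of $L_Gx=b$ while the graph $G$ and the demand vector $b$ both change. Durfee, Gao, Goranci and Peng [STOC'19] introduced this problem and solved it in $\Ot(n^{11/12}\epsilon^{-5})$ amortized time per operation on unweighted graphs of bounded degree.

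We give a solver with $n^{o(1)}$ amortized update and query time for general weighted graphs and demand vectors of arbitrary support. Between two updates, all queried entries come from a single vector of relative error $\epsilon$ in the energy norm. The result holds for polynomially bounded inputs and every $\epsilon\ge n^{-o(1)}$, and it extends to symmetric diagonally dominant systems. The guarantees hold with high probability against an oblivious adversary.

The construction transfers the bootstrapping method of Forster, Goranci, Nazari and Skarlatos from distance oracles to linear systems. In place of decremental hub labels for distances, we build a decremental structure with small recourse in which the potential of a vertex is a weighted average over its hubs.
\end{abstract}

\section{Introduction}

Linear systems in graph Laplacians describe electrical networks, random walks and discretized elliptic equations, and they are a basic subroutine in graph algorithms. Given a weighted graph $G$ and a demand vector $b$, the task is to find potentials $\tilde x$ with
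\[
\|\tilde x-x^*\|_G\le\epsilon\|x^*\|_G,\qquad\text{where } L_Gx^*=b \text{ and } \|x\|_G^2=x^\top L_Gx .
\]
The static problem has had a nearly linear time algorithm since the work of Spielman and Teng~\cite{ST14}.

In the \emph{fully dynamic} version, edges are inserted and deleted and entries of $b$ are changed. One update can change every potential, so the algorithm must represent $\tilde x$ implicitly and report entries on request. Durfee, Gao, Goranci and Peng~\cite{DGGP19} obtained $\Ot(n^{11/12}\epsilon^{-5})$ expected amortized time per operation on unweighted graphs of bounded degree. To our knowledge this bound has not been improved. On general weighted graphs one can maintain a spectral sparsifier~\cite{ADKKP16} and solve from scratch, at a cost of $\Ot(n\epsilon^{-2})$ per operation.

Most later work concerns effective resistances, where $b$ has two nonzero entries and the only output is the number $\|x^*\|_G^2$. The usual approach compresses the graph onto a small set of terminals that contains the support of $b$. A solver meets two further obstacles. First, the support of $b$ may be the whole vertex set. Second, entries that are accurate one at a time need not form an accurate vector. On a path carrying unit current the potentials are $1,2,\dots,n$, and independent relative errors of size $\epsilon$ give a relative error of order $\epsilon n$ in the energy norm. This leads to the following question.

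\begin{center}
\emph{Can the solution of an arbitrary Laplacian system be maintained\\ in subpolynomial time per update and query?}
\end{center}

\subsection{Our result}

We show that it can. Call a number \emph{polynomially bounded} if it is zero or its absolute value lies in $[n^{-c},n^c]$ for a fixed constant $c$.

\begin{corollary}\label{cor:main}
Let $1/n\le\epsilon\le1/2$. Let $G$ be an undirected graph on $n$ vertices and $b$ a demand vector, initially empty and zero, that undergo edge insertions, edge deletions and changes of single entries. Assume that weights and demands are polynomially bounded. There is a randomized data structure that answers the following queries whenever $L_Gx^*=b$ has a solution:
\begin{enumerate}
\item return the energy $\|x^*\|_G^2$ up to a factor $1\pm\epsilon$;
\item given a vertex $v$, return $\tilde x(v)$, where all answers between two consecutive updates agree with one vector $\tilde x$ satisfying $\|\tilde x-x^*\|_G\le\epsilon\|x^*\|_G$.
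\end{enumerate}
For any fixed sequence of polynomially many operations, with high probability all answers are correct and the amortized time per update and query is
\[
\exp\Big(O\Big(\sqrt{\log n\cdot\log(\epsilon^{-1}\log n)}\Big)\Big).
\]
\end{corollary}

The bound is $n^{o(1)}$ whenever $\epsilon\ge n^{-o(1)}$. It follows from the trade-off in Theorem~\ref{thm:tradeoff}, and it carries over to all symmetric diagonally dominant systems (Corollary~\ref{cor:sdd}). Both updates and queries must be chosen obliviously. The vector $\tilde x$ may depend on the order of the queries, but their number is not limited: querying every vertex produces a complete approximate solution.

Our starting point is the distance oracle of Forster, Goranci, Nazari and Skarlatos~\cite{FGNS23}. Their algorithm works in phases. A decremental hub labeling handles the old edges. The new edges and the hubs of their endpoints form a small sketch graph, which is passed to another fully dynamic oracle. Since the labels change rarely, the sketch receives few updates, and the reduction can be applied to its own output. We use the same plan for linear systems. It requires three ingredients.

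\emph{(1) Lazy demands.} We route the demand to the terminals by a static solve, and keep the resulting potential $\varphi$ while the terminal set grows. The error this causes is bounded by the energy of $\varphi$ in the Schur complement, which can be read off the sketch. When the error becomes noticeable, solving again lowers the energy of $\varphi$ by a fixed fraction. Hence few solves are needed in a phase.

\emph{(2) Stable walks.} The sketch is a sample of random walks, cut at their first terminals. An online rule adds a few extra terminals so that almost every walk is cut only polylogarithmically often. The recourse is then independent of the factor by which the graph shrinks.

\emph{(3) Harmonic hubs.} A queried vertex becomes a terminal and receives the weighted average of the values of its neighbors in the sketch, which we call its hubs. The errors made at successive vertices are orthogonal in the energy norm. A maximal inequality for the walks bounds their sum, however many vertices are queried.

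\subsection{Related Work}

\paragraph{General demands.}
The closest work is~\cite{DGGP19}. From it we take the sampling of Schur complements by two walks from an edge, the truncation of walks at new terminals, and the simulation of a walk from one new vertex to the next. That paper also projects the demand onto the terminals, with an error analysis that needs unit weights and bounded degree. Data structures that locate edges of large energy in a changing electrical flow have been developed for interior point methods~\cite{GLP21,BGJ+22}. They spend polynomial time per operation.

\paragraph{Effective resistances.}
Chen, Goranci, Henzinger, Peng and Saranurak~\cite{CGHPS20} applied the sparsifier of~\cite{DGGP19} hierarchically and obtained $n^{2/3+o(1)}$ amortized time for constant $\epsilon$. More recently, $\Ot(n^2)$ total update time was achieved for partially dynamic graphs~\cite{GKPZZ26}, and polylogarithmic update time for fully dynamic expanders~\cite{PSYZ26}. The first of these results limits recomputation through a monotone quantity, as our treatment of demands does. Exact maintenance requires polynomial time under the OMv conjecture~\cite{GHP18}.

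\paragraph{Sparsifiers with small recourse.}
For distances, vertex sparsifiers whose recourse is much smaller than their size reduction appear in~\cite{KMP24,HLS24}. Our rule for extra terminals combines a step resembling the choice of centers by Thorup and Zwick~\cite{TZ01} with the logarithmic method~\cite{BS80}. We bound resistances by distances in random subgraphs, following Kapralov and Panigrahy~\cite{KP12}. Averaging over hubs is a form of back substitution in approximate Gaussian elimination~\cite{KS16}, here with an elimination order that is revealed online and backwards.

\section{Preliminaries}

Graphs are undirected, have positive edge weights $w$ (conductances), and may have parallel edges. We write $\deg(v)$ for the weighted degree, $x|_T$ for the restriction of a vector, and $\|y\|_S=(y^\top Sy)^{1/2}$ for a positive semidefinite matrix $S$. The effective resistance is $R_G(u,v)=\max_x (x(u)-x(v))^2/\|x\|_G^2$. It is at most the sum of $1/w_e$ along any walk from $u$ to $v$.

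\paragraph{The dynamic problem.}
An instance starts with no edges and $b=0$. An \emph{update} inserts or deletes an edge or sets an entry of $b$. A \emph{query} asks for the potential of a vertex or for $\|x^*\|_G$, and is made only when $L_Gx^*=b$ is solvable. An \emph{epoch} is a maximal run of queries. An \emph{$(\alpha,\zeta)$-solver} guarantees, in each epoch, that the reported potentials agree with some $\tilde x$ such that
\[
\|\tilde x-x^*\|_G\le\alpha\|x^*\|_G+\zeta,
\]
and that the reported norm differs from $\|x^*\|_G$ by at most the same amount. An instance has \emph{type} $(m,U,W)$, with $U,W\ge1$, if it always has at most $m$ edges and at most $m$ nonzero demands, its weights lie in $[1/U,U]$, and $\|b\|_\infty\le W$. Vertices are kept in dictionaries, so isolated vertices without demand cost nothing.

The sequence of operations is independent of the random choices of the algorithm. Arithmetic on reals and drawing a uniform real take unit time. Throughout, $P$ is a common upper bound on the sizes, the number of operations, $U$, $W$ and the reciprocals of the error parameters. From here on, $\Ot(\cdot)$ hides a fixed power of $\log P$, and w.h.p.\ means with probability $1-P^{-c}$ for a constant $c$ of our choice. In the end $\log P=O(\log^3 n)$.

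\paragraph{Schur complements.}
Let $T$ be a set of \emph{terminals} that meets every component of $G$. For $y\in\R^T$, the \emph{harmonic extension} $X_Ty$ is the unique vector that equals $y$ on $T$ and satisfies $L_GX_Ty=0$ outside $T$. The \emph{Schur complement} is $\SC(G,T)=X_T^\top L_GX_T$. Harmonic extensions are $L_G$-orthogonal to vectors that vanish on $T$, so
\begin{equation}\label{eq:pyth}
\|x\|_G^2=\big\|x|_T\big\|^2_{\SC(G,T)}+\big\|x-X_T(x|_T)\big\|_G^2 .
\end{equation}
Adding an edge inside $T$ leaves $X_T$ unchanged and adds the same edge to $\SC(G,T)$. The Schur complement is the Laplacian of a graph on $T$. In it, distinct terminals $u,u'$ are joined with weight
\begin{equation}\label{eq:walks}
\sum_{u=v_0,v_1,\dots,v_k=u'}\ \frac{\prod_{i=1}^{k}w_{v_{i-1}v_i}}{\prod_{i=1}^{k-1}\deg(v_i)},
\end{equation}
where the sum is over all walks whose inner vertices lie outside $T$ (see, e.g.,~\cite{DGGP19}).

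\paragraph{Tools.} We use three known results.
\begin{itemize}
\item \emph{Static solver}~\cite{ST14}. Given a positive definite, diagonally dominant $M$ with $m$ nonzero entries and a vector $f$, w.h.p.\ one can find $x$ with $\|x-M^{-1}f\|_M\le\xi\|M^{-1}f\|_M$ in time $\Ot(m\log(1/\xi))$.
\item \emph{Even--Shiloach trees}~\cite{ES81}. In an unweighted graph of size $m$ under edge deletions, the distances from a fixed vertex set, truncated at $D$, can be maintained in total time $O(mD)$.
\item \emph{Matrix Bernstein}~\cite{Tro12}. Let $Y_i$ be independent random matrices of dimension $\poly(P)$ with $\|Y_i\|\le a$. If $\sum_i\E\,Y_iY_i^\top$ and $\sum_i\E\,Y_i^\top Y_i$ have norm at most $\nu$, then w.h.p.\ $\|\sum_i(Y_i-\E Y_i)\|=O(\sqrt{\nu\log P}+a\log P)$.
\end{itemize}

\section{Fully Dynamic Laplacian Solver}

Section~\ref{sec:reduction} defines decremental harmonic hub schemes and uses them to reduce an instance to a smaller one. Section~\ref{sec:scheme} constructs such a scheme with small recourse. Section~\ref{sec:final} iterates the reduction.

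\subsection{Reduction from a decremental harmonic hub scheme to a fully dynamic solver}\label{sec:reduction}

\begin{definition}[Decremental Harmonic Hub Scheme]\label{def:scheme}
A \emph{decremental harmonic hub scheme of error $\delta$} is given a connected simple graph $B_0$ and a vertex $g$, and chooses a terminal set $T_0\ni g$. It then processes \emph{requests}. A request names at most two vertices, which must become terminals, and may ask to delete the edge between them. The graph is promised to stay connected.

The scheme responds with a sequence of \emph{steps}. Step $t$ either adds one terminal $v_t$, which need not have been requested, or deletes the requested edge once both its ends are terminals. Let $B_t$ and $T_t$ be the graph and the terminal set after step $t$. The scheme explicitly maintains a graph $H_t$ on $T_t$. The neighbors of $v_t$ in $H_t$ are the \emph{hubs} of $v_t$. We require:
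\begin{enumerate}
\item $(1-\delta)\SC(B_t,T_t)\preceq L_{H_t}\preceq(1+\delta)\SC(B_t,T_t)$ for all $t$.
\item Suppose that steps $t_0+1,\dots,t_1$ all add terminals, and let $B=B_{t_0}$. Extend any $y\in\R^{T_{t_0}}$ to $\hat y\in\R^{T_{t_1}}$ by giving each $v_t$ in turn the average value of its hubs, weighted by the edges of $H_t$. Then
\[
\|X_{T_{t_1}}\hat y-X_{T_{t_0}}y\|_B\le\delta\,\|X_{T_{t_0}}y\|_B .
\]
\end{enumerate}
The \emph{recourse} is the total number of edges ever inserted into $H$, including those of $H_0$. A change of weight counts as a deletion and an insertion.
\end{definition}

The edges of $H_t$ at $v_t$ are inserted in step $t$, so the recourse also bounds the total size of all hub sets.

\begin{lemma}\label{lem:reduction}
Let $0<\delta\le1/10$, $0\le\alpha\le1$, $0<\zeta\le1$, $\ell\le m$ and $U_1=3m^2U/\delta^2$. Let $\mathcal A$ be a scheme for $\ell$ requests on graphs with at most $4m+1$ vertices and edges and weights in $[1/U_1,U_1]$. Suppose that w.h.p.\ it has error $\delta$, total time $T_{\mathcal A}$, $\Ot(\ell)$ terminals and recourse $\Ot(\ell/\delta^2)$, and that the weights of $H$ lie in $[1/U',U']$, where $U'\ge U_1$.

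Then there are $\beta=\Ot(\delta^{-2})$, $W'=W\poly(m,U,1/\delta)$ and an absolute constant $C\ge 1$ with the following property. Given an $(\alpha,\zeta)$-solver $\mathcal B$ for type $(\beta\ell,U',W')$ with amortized time $t_{\mathcal B}$, there is an $(\alpha+C\delta,C\zeta)$-solver $\mathcal C$ for type $(m,U,W)$ with amortized time
\[
O(T_{\mathcal A}/\ell)+\Ot\big(m/(\ell\delta^2)\big)+O(\beta)\cdot t_{\mathcal B}.
\]
\end{lemma}

\begin{proof}
We describe $\mathcal C$, bound its error, and then count its work. We assume throughout that the calls to $\mathcal A$, to $\mathcal B$ and to the static solver succeed.

\paragraph{Reduction.}
A phase consists of $\ell$ operations. At its start, let $V_0$ be the set of at most $3m$ vertices that have an edge or a nonzero demand. Form $B$ from $G[V_0]$ by merging parallel edges and joining each vertex of $V_0$ to a new vertex $g$ by a \emph{leak edge} of weight $\eta=1/U_1$. Put $b(g)=0$. Start $\mathcal A$ on $B$ and $g$, and start a fresh copy of $\mathcal B$. Leak edges are never deleted, so $B$ stays connected.

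An update of an edge $uv$ becomes a request to make $u$ and $v$ terminals and to delete $uv$ from $B$ if it is still there. The current total weight between $u$ and $v$ is then stored in a separate graph $I$. An update of $b(v)$ becomes a request to make $v$ a terminal. Vertices outside $V_0\cup\{g\}$ need no requests: we regard them as members of the terminal set $T$ that are isolated in $B$ and $H$. Thus $G^+=B+I$ is the current graph together with the leak edges, and all edges of $I$ lie inside $T$. The edges and the demand of a non-terminal are the same as at the start of the phase.

We keep a vector $\varphi$, which is recomputed by a \emph{refresh}. Let $\zeta_0=\delta^2\zeta/16$. A refresh calls the static solver with accuracy $1/\poly(P)$ to find $\varphi$ such that $\varphi|_T=0$ and
\begin{equation}\label{eq:residual}
\|r\|_2\le\zeta_0\sqrt\eta,\qquad\text{where $r=b-L_B\varphi$ outside $T$ and $r=0$ on $T$.}
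\end{equation}
Later operations only set entries of $r$ to zero, so \eqref{eq:residual} remains true, although $\varphi$ need not vanish on the new terminals. We maintain $L_B\varphi$, $\|\varphi\|_B$ and $\|\varphi|_T\|_H$ with constant work per change of $B$ or $H$. We refresh at the start of the phase, and after any update at whose end
\begin{equation}\label{eq:refresh}
\|\varphi\|_B>\zeta\quad\text{and}\quad\big\|\varphi|_T\big\|_H>\delta\|\varphi\|_B .
\end{equation}

The instance given to $\mathcal B$ is the \emph{sketch} $G'=H+I$, with demands
\[
b'(v)=b(v)-(L_B\varphi)(v)\ \text{ for }v\in T\setminus\{g\},\qquad b'(g)=-\sum_{v\in T\setminus\{g\}}b'(v).
\]
During an epoch we buffer all changes to this instance, and pass them on at the next update. Hence an epoch of $\mathcal C$ lies within one epoch of $\mathcal B$.

Consider an epoch. Let $T$ denote the terminal set at its start, and let $\tilde y$ be the vector from which $\mathcal B$ answers. We define $\hat y(v)=\tilde y(v)-\varphi(v)$ for $v\in T$ and evaluate these entries on demand by querying $\mathcal B$. If the potential of a non-terminal $v$ is queried, we request that $v$ become a terminal. Each terminal that $\mathcal A$ adds receives the weighted average of $\hat y$ over its hubs. The answer to a potential query at any vertex $v$ is $\varphi(v)+\hat y(v)$. The answer to a norm query is $(\|\varphi\|_B^2+N'^2)^{1/2}$, where $N'$ is the norm reported by $\mathcal B$.

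A phase may run out just before a query. In that case we obtain $N'$, evaluate $\hat y$ on all terminals that are not isolated in $G^+$, and compute its harmonic extension to relative error $\delta$ in $\|\cdot\|_B$. For this, extend $\hat y$ by the constant $\hat y(g)$. Since $B$ is connected, this vector has energy within a factor $\poly(P)$ of the optimum, and one static solve finds the correction on the non-terminals. We answer from the resulting table until the next update, which opens a new phase. An isolated vertex keeps any value already reported and otherwise gets $0$.

The operations sent to $\mathcal A$ depend only on the input. Those sent to $\mathcal B$ do not depend on the answers of $\mathcal B$. Both therefore face an oblivious adversary.

\paragraph{Correctness.}
Fix an epoch, and let $T$ and $H$ be as at its start. Write $N=\|x^*\|_G$, $X=X_T$, $S_B=\SC(B,T)$ and $S=S_B+L_I=\SC(G^+,T)$. By Property~1, $(1-\delta)S\preceq L_{G'}\preceq(1+\delta)S$.

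We first account for the leak edges. Let $x^+$ solve $L_{G^+}x^+=b$. Shift $x^*$ so that it has a zero in each component of $G$, and put $x^*(g)=0$. Then $x^*(v)^2\le mUN^2$ for all $v$, so the leak edges contribute at most $3m\eta\cdot mUN^2=\delta^2N^2$ to the energy of $x^*$. Let $F_G(x)=2b^\top x-\|x\|_G^2$, which equals $N^2-\|x-x^*\|_G^2$. Since $x^+$ maximizes $F_{G^+}$,
\[
N^2\ge F_G(x^+)\ge F_{G^+}(x^+)=\|x^+\|_{G^+}^2\ge F_{G^+}(x^*)\ge(1-\delta^2)N^2 .
\]

Next we account for the residual. Let $\bar b$ be obtained from $b$ by moving the demand $r(v)$ from each non-terminal $v$ to $g$. This can be done along the leak edges with energy at most $\zeta_0^2$, by~\eqref{eq:residual}. So $L_{G^+}\bar x=\bar b$ has a solution, and $\|\bar x-x^+\|_{G^+}\le\zeta_0$. Together,
\begin{equation}\label{eq:xbar}
\|\bar x-x^*\|_G\le\delta N+\zeta\qquad\text{and}\qquad\big|\,\|\bar x\|_{G^+}-N\big|\le\delta N+\zeta .
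\end{equation}

Put $\bar y=\bar x|_T$ and $\bar\varphi=\varphi-X(\varphi|_T)$. Both $\bar\varphi$ and $\bar x-X\bar y$ vanish on $T$ and are mapped by $L_B$ to $\bar b$ outside $T$, so they are equal. By~\eqref{eq:pyth},
\begin{equation}\label{eq:split}
\bar x=\bar\varphi+X\bar y,\qquad \|\bar x\|_{G^+}^2=\|\bar\varphi\|_B^2+\|\bar y\|_S^2,\qquad \|\varphi\|_B^2=\|\bar\varphi\|_B^2+\big\|\varphi|_T\big\|_{S_B}^2 .
\end{equation}
Condition~\eqref{eq:refresh} fails at the start of the epoch. Hence $\|\varphi|_T\|_{S_B}\le\max(\zeta,2\delta\|\varphi\|_B)$, and \eqref{eq:xbar} and \eqref{eq:split} give
\begin{equation}\label{eq:stale}
\big\|\varphi|_T\big\|_{S_B}=O(\delta N+\zeta).
\end{equation}

The vector $\bar b-L_B\varphi$ vanishes outside $T$ and sums to zero, so it equals $b'$ on $T$. Therefore
\[
b'=X^\top(\bar b-L_B\varphi)=S\bar y-S_B\,\varphi|_T .
\]
In particular $b'$ lies in the range of $S$, which is the range of $L_{G'}$, and the queries to $\mathcal B$ are legal. Let $L_{G'}y'=b'$. Then $L_{G'}(y'-\bar y)=(S-L_{G'})\bar y-S_B\,\varphi|_T$. Taking the inner product with $y'-\bar y$ and using $S_B\preceq S$, we get
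\[
(1-\delta)\|y'-\bar y\|_S\le\delta\|\bar y\|_S+\big\|\varphi|_T\big\|_{S_B}=O(\delta N+\zeta).
\]
The guarantee of $\mathcal B$ now yields
\begin{equation}\label{eq:inner}
\|\tilde y-\bar y\|_S\le\alpha N+O(\delta N+\zeta)\qquad\text{and}\qquad\big|N'-\|\bar y\|_S\big|\le\alpha N+O(\delta N+\zeta).
\end{equation}
By \eqref{eq:xbar}--\eqref{eq:inner}, the reported norm has error $\alpha N+O(\delta N+\zeta)$.

Let $T'$ be the terminal set at the end of the epoch. All reported potentials agree with $\tilde x=\varphi+X_{T'}\hat y$. With $y=\tilde y-\varphi|_T$, equation~\eqref{eq:split} gives
\[
\tilde x-\bar x=(X_{T'}\hat y-Xy)+X(\tilde y-\bar y).
\]
The first term vanishes on $T$, so it has the same norm in $G^+$ as in $B$. By Property~2 this norm is at most $\delta\|y\|_{S_B}=O(\delta N+\zeta)$. The second term has norm $\|\tilde y-\bar y\|_S$. With \eqref{eq:xbar} and \eqref{eq:inner} we conclude that $\|\tilde x-x^*\|_G\le\alpha N+O(\delta N+\zeta)$. If the epoch ends with a table, then the table agrees with all earlier answers and adds an error of $O(\delta N+\zeta)$.

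\paragraph{Update and query time.}
We first count refreshes. Between refreshes $\|\varphi\|_B$ does not increase, because $B$ only loses edges. When \eqref{eq:refresh} holds we have $\|\varphi|_T\|_{S_B}^2\ge\delta^2\|\varphi\|_B^2/2$, and so $\|\bar\varphi\|_B\le(1-\delta^2/4)\|\varphi\|_B$ by~\eqref{eq:pyth}. Both $\bar\varphi$ and the new vector $\varphi_{\rm new}$ vanish on $T$ and satisfy~\eqref{eq:residual}. The non-terminal block of $L_B$ has smallest eigenvalue at least $\eta$, so they differ by at most $2\zeta_0$ in norm. Thus
\[
\|\varphi_{\rm new}\|_B\le(1-\delta^2/4)\|\varphi\|_B+2\zeta_0\le(1-\delta^2/8)\|\varphi\|_B .
\]
Initially $\|\varphi\|_B\le W\sqrt{m/\eta}+1$. Hence a phase has $\Ot(\delta^{-2})$ refreshes, and $\|b'\|_\infty\le W\poly(m,U,1/\delta)$ at all times.

A refresh takes $\Ot(m)$ time and changes $\Ot(\ell)$ entries of $b'$. Apart from refreshes, each step or update changes $O(1)$ entries of $b'$ and $O(1)$ edges of $I$. The changes to $H$ and the queries for hubs are bounded by the recourse, and the table needs $\Ot(\ell)$ queries. So $\mathcal B$ receives at most $\beta\ell$ operations in a phase, for some $\beta=\Ot(\delta^{-2})$. This also bounds the size of its instance.

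A phase therefore costs $T_{\mathcal A}+\Ot(m/\delta^2)+\beta\ell\,t_{\mathcal B}$, which we charge to the $\ell$ operations of the preceding phase. In the first phase $V_0$ is empty and $\mathcal A$ is not needed. There each operation causes $O(1)$ operations of $\mathcal B$, and a table of size $O(\ell)$ is built only after $\ell$ operations.
\end{proof}

\subsection{Decremental harmonic hub scheme}\label{sec:scheme}

This section proves the following lemma. The running time may depend polynomially on the size reduction $m/\ell$, but the recourse per request does not.

\begin{lemma}\label{lem:scheme}
Let $m$ be a power of two, $\sqrt m\le\ell\le m$ and $0<\delta\le1/10$. There is a decremental harmonic hub scheme for $\ell$ obliviously chosen requests on graphs with at most $m$ vertices and edges and weights in $[1/U,U]$ such that w.h.p.\ it has error $\delta$, uses $\Ot(\ell)$ terminals, has recourse $\Ot(\ell/\delta^2)$, and takes total time $m\poly(m/\ell,1/\delta,\log P)$. The weights of $H$ lie in $[1/U',U']$ with $U'=U\poly(m,1/\delta,\log P)$.
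\end{lemma}

We call the sequence $(B_t,T_t)$ the \emph{schedule}, and write $S_t=\SC(B_t,T_t)$ and $R_t=R_{B_t}$. There are at most $2m$ steps, and $R_t(u,v)\le mU$ for all $u,v,t$. We put each vertex into $T_0$ independently with probability $\ell/m$. More terminals are added to $T_0$ below.

\paragraph{Killed walks.}
For $\theta>0$, a \emph{$\theta$-walk} at a vertex $v$ chooses an incident edge $e$ with probability $w_e/\deg(v)$. It then dies with probability $\min(1,\theta/w_e)$ and otherwise crosses $e$. Its \emph{list} consists of the first $s$ distinct vertices it visits, in order, or of all of them if there are fewer. Here $s=\Theta((m/\ell)\log P)$ with a large constant.

A \emph{scale} is a power of two in $[\sigma_0,U]$, where $\sigma_0$ is the largest power of two below $\delta/(100m^3U)$. Place the edges of $B_0$ in $m$ slots, some possibly empty. An \emph{element} $\omega$ of scale $\sigma$ is drawn as follows. Choose a uniform slot and a uniform $\theta\in[\sigma,2\sigma)$. If the slot holds an edge $e$ with $w_e>\theta$, then $e$ is the \emph{root} of $\omega$, and $\omega$ stores the lists of two independent $\theta$-walks in $B_0$ from the ends of $e$. Otherwise $\omega$ has no root and no lists. We write $\Pr_\sigma$ and $\E_\sigma$ for this distribution.

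If the root of $\omega$ is in $B_t$, its \emph{support} at step $t$ consists of the vertices of each list up to and including the first terminal, or of the whole list if it has none. Otherwise the support is empty. Supports only shrink over time. We call $\omega$ \emph{active} if its root is in $B_t$, both lists contain terminals, and their first terminals $u,u'$ differ. These are the \emph{ends} of $\omega$. Edges at non-terminals are never deleted, so up to its first terminal a walk in $B_0$ is distributed as a walk in $B_t$.

A list can be sampled in $\Ot(\poly(s))$ time, as in~\cite{DGGP19}. Let $A$ be the set visited so far. The transition matrix restricted to $A$ has row sums below one. By inverting an $|A|\times|A|$ matrix we obtain the expected number $n_v$ of visits to each $v\in A$ before the walk dies or leaves $A$. The walk first chooses an edge out of $A$ at $v$, namely $e$, with probability $n_vw_e/\deg(v)$. With the remaining probability it dies earlier. We sample $v$, draw $e$ from a search tree over the edge weights at $v$ with at most $s$ edges excluded, and toss the coin for crossing $e$.

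For the analysis, call an active element \emph{long} at step $t$ if $\sigma R_t(u,u')>C_0\log P$, where $C_0$ is a large constant. Let $L_t(\omega)$ be the Laplacian of the unit edge $uu'$ if $\omega$ is active and not long, and zero otherwise.

\begin{lemma}\label{lem:mean}
W.h.p.\ over the random part of $T_0$, the following holds for every schedule and step. An element is long with probability at most $P^{-c}$, for any desired constant $c$, and
\[
\Big(1-\frac{\delta}{50m}\Big)S_t\preceq\sum_\sigma\sigma m\,\E_\sigma L_t(\omega)\preceq S_t .
\]
\end{lemma}

\begin{proof}
Write $a_+=\max(a,0)$. Differentiating $\prod_i(w_i-\theta)_+$ in $\theta$ shows that
\[
\prod_{i=1}^kw_i=\int_0^\infty\sum_{i=1}^k\mathbf 1[w_i>\theta]\prod_{j\ne i}(w_j-\theta)_+\,d\theta .
\]
Substitute this into~\eqref{eq:walks}. After division by the degrees, the $i$-th product is the probability that two independent $\theta$-walks from the ends of the $i$-th edge follow the given walk back to $u$ and forward to $u'$. Hence $S_t$ would equal the sum in the lemma if we included all $\theta<\sigma_0$, did not cut lists at $s$ entries, and kept long elements. Each omission removes a Laplacian on $T_t$, which proves the upper bound.

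A Laplacian on $T_t$ of total weight $a$ is at most $a\,mU\,S_t$. The range $\theta<\sigma_0$ has total weight at most $\sigma_0m$, so it contributes at most $\frac{\delta}{100m}S_t$. A list of $s$ vertices misses the random part of $T_0$ with probability at most $e^{-s\ell/m}$. By Markov's inequality, w.h.p.\ this part is such that an element has a full list missing it with probability at most $P^{-c}$.

Finally, a $\theta$-walk survives a given edge sequence with probability at most $\exp(-\theta\sum_e1/w_e)$. So it covers total resistance more than $a/\theta$ with probability at most $e^{-a}$. The root has resistance below $1/\theta$, and $\theta\ge\sigma$. Thus an element is long with probability at most $P^{-c}$ if $C_0$ is large. For large $c$, the last two omissions together contribute at most $\frac{\delta}{100m}S_t$.
\end{proof}

Let $\osc_t(x,\omega)$ be the maximum minus the minimum of $x$ on the support of $\omega$ at step $t$, and zero if the support is empty. The next lemma is a maximal inequality, in the spirit of those known for reversible Markov chains~\cite{NPSS06}.

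\begin{lemma}\label{lem:maximal}
For a fixed schedule, step $t$, vector $x$ and $\xi>0$,
\[
\sigma m\Pr\nolimits_\sigma[\osc_t(x,\omega)\ge\xi]\le75\,\|x\|_{B_t}^2/\xi^2
\qquad\text{and}\qquad
\sigma m\,\E_\sigma\osc_t(x,\omega)^2=O(\log P)\,\|x\|_{B_t}^2 .
\]
\end{lemma}

\begin{proof}
Fix $\theta\ge\sigma$ and let $a=\xi/5$. It suffices to consider complete $\theta$-walks in $B_t$. Let $L'$ be the Laplacian of $B_t$ with weights $(w_e-\theta)_+$, and let $q(v)=\sum_{e\ni v}\min(w_e,\theta)$.

For an integer $j$, put $A_0=\{v:x(v)\le ja\}$ and $A_1=\{v:x(v)\ge(j+1)a\}$. Let $p(v)$ be the probability that the walk from $v$ visits $A_1$. Then $p=1$ on $A_1$, and $(L'p)(v)=-q(v)p(v)$ elsewhere. Let $\psi$ be a $[0,1]$-valued minimizer of $\psi^\top L'\psi$ subject to $\psi=0$ on $A_0$ and $\psi=1$ on $A_1$. The vector $L'\psi$ is nonpositive on $A_0$ and zero outside $A_0\cup A_1$. Hence
\[
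\sum_{v\in A_0}q(v)p(v)\le-(\mathbf 1-\psi)^\top L'p=p^\top L'\psi\le\sum_{v\in A_1}(L'\psi)(v)=\psi^\top L'\psi\le\|\psi_j\|_{B_t}^2,
\]
where $\psi_j$ is $x/a-j$ clipped to $[0,1]$.

On each edge, the absolute differences of the functions $\psi_j$ sum to that of $x/a$. So $\sum_j\|\psi_j\|_{B_t}^2\le\|x\|_{B_t}^2/a^2$. If $x(v)\in((j-1)a,ja]$, then $v\in A_0$, and a walk from $v$ along which $x$ rises by $2a$ visits $A_1$. Summing over $j$, and repeating the argument for $-x$, we get
\[
\sum_vq(v)\Pr\big[\text{the walk from $v$ visits some $v'$ with }|x(v')-x(v)|\ge2a\big]\le2\|x\|_{B_t}^2/a^2 .
\]
At most $q(v)/\theta$ edges at $v$ have weight above $\theta$. Also, at most $\|x\|_{B_t}^2/(\theta a^2)$ edges of weight above $\theta$ have an $x$-difference of $a$ or more. An oscillation of $5a$ requires a deviation of $2a$ on one of the two walks or a difference of $a$ on the root. Its probability is thus at most $3\|x\|_{B_t}^2/(m\theta a^2)$, which proves the first bound.

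For the second bound, note that $\osc_t(x,\omega)^2\le mU\|x\|_{B_t}^2$ always. Values of $\osc_t(x,\omega)^2$ below $\|x\|_{B_t}^2/(\sigma m)$ contribute at most $\|x\|_{B_t}^2$. Each of the $O(\log P)$ dyadic ranges in between contributes $O(\|x\|_{B_t}^2)$ by the first bound.
\end{proof}

\paragraph{Choosing the terminals.}
The \emph{live prefix} of a list is the part strictly before its first terminal, or the whole list if it has none. A list is \emph{cut} when a vertex of its live prefix becomes a terminal. The requests alone may cut many lists $s$ times each, for example by moving along a path. A few extra terminals prevent this.

\begin{lemma}\label{lem:lists}
Consider $M\le\poly(P)$ lists of length at most $s$, an initial terminal set, and $\ell$ rounds, in each of which at most two vertices are requested as terminals. A deterministic online algorithm adds $\Ot(\ell)$ terminals in total, including the requested ones and some before the first round, such that each list is cut in only $\Ot(1)$ rounds. It takes time $\Ot((M+\ell)s^2)$.
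\end{lemma}

\begin{proof}
We first show how to \emph{thin} a group $F$ of lists to a threshold $\mu\ge1$, so that each vertex lies in at most $\mu$ of their live prefixes. Call a vertex \emph{heavy} if it lies in more. In a live prefix with $h$ heavy vertices, mark the first $\lceil h/2\rceil$ of them. At least half of all occurrences of heavy vertices are marked. So if there is a heavy vertex, some vertex is marked in more than $\mu/2$ lists. Make it a terminal, and repeat.

Each such choice at least halves $h$ in more than $\mu/2$ lists, and $h$ never grows. Thinning therefore adds at most $2|F|(1+\log_2s)/\mu$ terminals. We keep the numbers of marks in a heap and recompute the marks of a list whenever its $h$ drops. This takes time $\Ot(|F|s^2)$.

Now pad with empty lists so that $M=2^a\ell$ for an integer $a\ge0$. Put $\mu_i=2^{a-i}$ and $\kappa=\lceil C_1\log^4P\rceil$ for a large constant $C_1$. A list \emph{joins class $i$} as soon as it has been cut in $i\kappa$ rounds, and it stays in its earlier classes. All lists join class $0$ before the first round. When a nonempty list joins class $a$, we make its first vertex a terminal, so it is never cut again.

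A class $i<a$ is divided into groups whose sizes are distinct powers of two. A new member forms its own group. Groups of equal size are merged, and each new group is thinned to $\mu_i$. In each round we add the requested vertices and then process lists that must join a class until none is left. Each list is cut in at most $a\kappa=\Ot(1)$ rounds.

We claim that class $i$ never has more than $\mu_i\ell$ members. As long as this holds, the groups of one size in one class add $O(\ell\log P)$ terminals in total, and class $a$ adds at most $\ell$. So $O(\ell\log^3P)$ terminals are added overall. At the start of any round, a vertex lies in $O(\mu_i\log P)$ live prefixes of class $i<a$. Hence there are only $O(\mu_i\ell\log^4P)$ pairs consisting of a round and a list that was in class $i$ at its start and is cut in it.

Consider the first moment at which a list is about to violate the claim, say by joining class $i+1$. Each of the $\mu_i\ell/2$ members of that class accounts for $\kappa$ such pairs. This is impossible for large $C_1$, which proves the claim. Each list takes part in $O(\log^2P)$ thinnings, which gives the time bound.
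\end{proof}

The terminals must be independent of the elements from which we build $H$. We therefore run Lemma~\ref{lem:lists} on separate elements. Put $J=2s+1$, and draw $J^2m$ \emph{scouts} of each scale. Apply the lemma to their lists, starting from $g$ and the random part of $T_0$, with one round per request. The terminals added before the first round complete $T_0$. The terminals of each later round are added one per step in uniformly random order, followed by the requested deletion. This defines the schedule. W.h.p.\ it has at most $Z$ terminals, for a fixed bound $Z=\Ot(\ell)$ with $Z\ge\ell$.

For an element $\omega$, let $j_t(\omega)\le J$ be one plus the number of steps among $1,\dots,t$ that cut one of its lists.

\begin{lemma}\label{lem:stable}
There is $\lambda=\Ot(1)$ such that w.h.p.\ the schedule satisfies, for every scale,
\[
\Pr\nolimits_\sigma\big[\max\nolimits_tj_t(\omega)>\lambda\big]=\Ot\big(Z/(J^2m)\big).
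\]
\end{lemma}

\begin{proof}
Within a round, the cuts of a list correspond to prefix minima of a random permutation. There are $O(\log P)$ of them w.h.p. So for some $\lambda=\Ot(1)$, w.h.p.\ no scout has $j_t>\lambda$.

Whether a given element exceeds $\lambda$ depends only on $T_0$ and the order of the later terminals. There are at most $(Z+1)(m+1)^Z$ choices for these. If a fixed choice makes an element exceed $\lambda$ with probability more than $p$, then all scouts of that scale avoid this with probability at most $e^{-pJ^2m}$. A union bound with $p=\Theta(Z\log P/(J^2m))$ finishes the proof.
\end{proof}

From now on we condition on a schedule for which Lemmas~\ref{lem:mean} and~\ref{lem:stable} hold. All further random choices are independent of it.

\paragraph{Resistance labels.}
To sample few elements we need upper bounds on the resistance between their ends. For each scale $\sigma$ and each $k\in\{1,2,4,\dots,m\}$, repeat the following $\Theta(\log P)$ times independently.

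Draw $k$ elements of scale $\sigma$. Let $\Gamma_t$ be the unweighted bipartite graph that joins each of them to the vertices of its support at step $t$. This graph has at most $2m$ nodes and only loses edges. Put $D=4\log_2m+4$ and $D'=2(D+1)(\log_2m+3)$. For each density in $\{1/2,1/4,\dots,1/(8m)\}$, draw $\Theta(\log P)$ random node sets $A$ of that density. Maintain $\min(\dist_{\Gamma_t}(v,A),D')$ for all $v$ with Even--Shiloach trees. These are the coordinates used in the embeddings of Bourgain~\cite{Bou85} and Matou\v{s}ek~\cite{Mat96}.

All these numbers together form the \emph{label} of $v$. It has $\Ot(1)$ nondecreasing integer coordinates bounded by $D'$, so it changes $\Ot(1)$ times in total. Two vertices are \emph{$(\sigma,k)$-near} if all their coordinates for $\sigma$ and $k$ differ by at most $D$. For an active element of scale $\sigma$, let $k_t(\omega)$ be the least $k$ for which its ends are $(\sigma,k)$-near, or $m$ if there is none. For an inactive element put $k_t(\omega)=1$.

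\begin{lemma}\label{lem:labels}
W.h.p.\ the labels have the following properties for every scale $\sigma$.
\begin{enumerate}
\item If $\omega$ is active and not long at step $t$, with ends $u,u'$, then $\sigma R_t(u,u')=\Ot(k_t(\omega)/m)$.
\item $\E_\sigma\max_tk_t(\omega)=\Ot(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $k_t(\omega)=m$ this is the definition of not being long. Otherwise it suffices to show, for fixed $t,u,u',k$ with $\sigma R_t(u,u')\ge40D'^2k/m$, that w.h.p.\ $u$ and $u'$ are not $(\sigma,k)$-near.

Choose $x$ with $x(u)-x(u')=1$ and $\|x\|_{B_t}^2=1/R_t(u,u')$. A path of length at most $D'$ from $u$ to $u'$ in $\Gamma_t$ contains an element of oscillation at least $2/D'$. By Lemma~\ref{lem:maximal}, the expected number of such elements is at most $75kD'^2/(4\sigma mR_t(u,u'))\le1/2$. So w.h.p.\ $\dist_{\Gamma_t}(u,u')>D'$ in some repetition.

In that repetition, let $A_i$ be the ball of radius $i(D+1)$ around $u$ for even $i$, and around $u'$ for odd $i$. Some $i\le\log_2(2m)$ has $|A_{i+1}|\le2|A_i|$, and these two balls are disjoint. A random set of density between $1/(4|A_i|)$ and $1/(2|A_i|)$ meets $A_i$ and misses $A_{i+1}$ with constant probability. The corresponding coordinates of $u$ and $u'$ then differ by more than $D$. W.h.p.\ one of our sets does this.

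(2) Fix $k$ and one repetition. Say that a set $F$ of elements \emph{covers} $\omega$ if, at every step at which $\omega$ is active, its ends are within distance $D$ in the bipartite graph formed by $F$ alone. We claim that some $F$ consisting of at most $2Z$ of the $k$ drawn elements covers all of them.

Start with $F=\emptyset$ and go through the steps in reverse order. Whenever a drawn element is active and its ends are at distance more than $D$, add it to $F$ and record an edge between these ends. In reverse time supports only grow, so the ends of a recorded edge stay within distance $2$. Hence the recorded edges contain no cycle of length at most $D/2+1$. They span at most $\min(Z,m)$ vertices. If there were more than $2Z$ of them, they would contain a subgraph of minimum degree $3$, and thus a cycle of length at most $2\log_2m+2=D/2$. This proves the claim.

We now use the sample compression argument of~\cite{LW86}. Suppose that $k\ge4Z$. Fix one of the at most $(k+1)^{2Z}$ possible index sets for $F$, and condition on its elements. If they fail to cover a random element with probability more than $p$, then they cover all other drawn elements with probability at most $e^{-pk/2}$. By a union bound, w.h.p.\ the drawn elements fail to cover a random element with probability $O(Z\log P/k)$. For $k<4Z$ this bound is trivial.

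Vertices within distance $D$ in every repetition are near. So $\Pr_\sigma[\max_tk_t(\omega)>k]=\Ot(Z/k)$, and summing over the powers of two proves (2).
\end{proof}

We condition on these two properties as well.

\paragraph{The graph $H$.}
Let $\gamma=\Ot(\delta^{-2})$ be a sufficiently large integer. For each scale draw $\gamma Jm$ new elements, each with a uniform threshold $z(\omega)\in[0,1]$. An element is \emph{selected} at step $t$ if it is active and $z(\omega)\le j_t(\omega)k_t(\omega)/(Jm)$. It then contributes to $H_t$ an edge between its ends, of weight
\[
c_t(\omega)=\frac{\sigma m}{\gamma\,j_t(\omega)\,k_t(\omega)} .
\]
Otherwise we put $c_t(\omega)=0$. The factor $j_t$ samples an element more often the more it has been cut. It is needed for Property~2.

\begin{proof}[Proof of Lemma~\ref{lem:scheme}]
The weights of $H$ lie in $[\sigma_0/(\gamma J),mU]$, and the number of terminals is at most $Z$.

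\emph{Time and recourse.} We keep pointers from each vertex to its occurrences in lists, and to the elements of which it is an end. An element is examined again only when one of its lists is cut, its root is deleted, or the label of one of its ends changes. This happens $\Ot(\max_tj_t(\omega))$ times. Together with sampling, Lemma~\ref{lem:lists} and the Even--Shiloach trees, the total time is $m\poly(s,1/\delta,\log P)$.

Call $\omega$ \emph{stable} if $\max_tj_t(\omega)\le\lambda$. By Lemma~\ref{lem:labels}(2), an element is stable and selected at some step with probability $\Ot(\lambda Z/(Jm))$. By a Chernoff bound there are w.h.p.\ $\Ot(\gamma Z)$ such elements, and each causes $\Ot(1)$ insertions. By Lemma~\ref{lem:stable} there are w.h.p.\ $\Ot(\gamma Z/J+1)$ unstable elements, and each causes $\Ot(J)$ insertions. Since $\ell\ge\sqrt m$ gives $J=\Ot(\ell)$, the recourse is $\Ot(\ell/\delta^2)$.

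\emph{Property 1.} By Lemma~\ref{lem:mean}, w.h.p.\ none of the new elements is long at any step. We may therefore analyze the graph in which $c_t(\omega)$ is set to zero whenever $\omega$ is long.

Work in the space of vectors modulo constants, with inner product $\langle x,x'\rangle=x^\top L_{B_t}x'$. Let $Q_t$ be the orthogonal projection $x\mapsto X_{T_t}(x|_{T_t})$. Its quadratic form is that of $S_t$. For an active element with ends $u,u'$, let $\chi_t(\omega)$ be the vector with $\langle\chi_t(\omega),x\rangle=x(u)-x(u')$ for all $x$, so that $\|\chi_t(\omega)\|^2=R_t(u,u')$. For an inactive element put $\chi_t(\omega)=0$. The quadratic form of $H_t$ is that of the operator
\[
\widehat Q_t=\sum_\omega c_t(\omega)\,\chi_t(\omega)\chi_t(\omega)^* .
\]
If $\omega$ is active and not long, the mean of $c_t(\omega)$ over $z(\omega)$ is $\sigma/(\gamma J)$. Lemmas~\ref{lem:mean} and~\ref{lem:labels}(1) therefore give, for some $\tau=\Ot(1/\gamma)$,
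\begin{equation}\label{eq:moments}
\Big(1-\frac{\delta}{50m}\Big)Q_t\preceq\E\,\widehat Q_t\preceq Q_t
\qquad\text{and}\qquad
c_t(\omega)\|\chi_t(\omega)\|^2\le\frac{\tau}{j_t(\omega)} .
\end{equation}
The summands of $\widehat Q_t$ are independent. Matrix Bernstein with $a=\nu=\tau$ shows that w.h.p.\ $\|\widehat Q_t-Q_t\|\le\delta$ for all $t$, if $\gamma$ is large enough. Applied to harmonic extensions, this is Property~1.

\emph{Property 2.} Fix $t_0<t_1$ as in Definition~\ref{def:scheme}. The graph, and hence the inner product, is the same for all $t\in[t_0,t_1]$. All sums over $t$ below range over $t_0<t\le t_1$. The operator $\Pi_t=Q_t-Q_{t-1}$ projects onto the line spanned by $X_{T_t}\mathbf 1_{v_t}$, and these lines are mutually orthogonal.

Let $x=X_{T_{t_1}}\hat y$. The averaging rule is well defined because $H_t$ is connected by Property~1. It says that $L_{H_t}(\hat y|_{T_t})$ vanishes at $v_t$, that is, $\Pi_t\widehat Q_tx=0$. Since $Q_{t_0}x=X_{T_{t_0}}y$, we obtain
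\[
x-X_{T_{t_0}}y=\sum_t\Pi_tx=\Delta x,\qquad\text{where }\ \Delta=\sum_t\Pi_t(Q_t-\widehat Q_t).
\]
If $\|\Delta\|\le\delta/2$, then $\|x\|\le2\|X_{T_{t_0}}y\|$, and Property~2 follows for all $y$ at once. By~\eqref{eq:moments}, $\|\E\Delta\|\le2m\cdot\delta/(50m)=\delta/25$. It remains to show that $\sum_\omega Y_\omega$ is concentrated, where
\[
Y_\omega=\sum_tc_t\,\Pi_t\chi_t\chi_t^* .
\]
Here we omit the argument $\omega$ on the right. The operators $Y_\omega$ are independent.

We have $\Pi_t\chi_t=0$ unless $v_t$ is an end of $\omega$ at step $t$, and then step $t$ cuts a list of $\omega$. Let $\sum_t'$ denote the sum over these steps. The values $j_t$ are distinct on them, so \eqref{eq:moments} gives
\[
\|Y_\omega\|\le\sum\nolimits_t'c_t\|\chi_t\|^2\le\sum\nolimits_t'\frac{\tau}{j_t}\le\rho,\qquad\text{where }\ \rho=\tau(1+\ln J).
\]
For the first variance, let $f$ be any vector. By the Cauchy--Schwarz inequality,
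\[
\|Y_\omega^*f\|^2=\Big\|\sum\nolimits_t'c_t\langle\chi_t,\Pi_tf\rangle\chi_t\Big\|^2\le\rho\sum_tc_t\langle\chi_t,\Pi_tf\rangle^2 .
\]
Summing over $\omega$ and using $\E\,\widehat Q_t\preceq Q_t$, we get $\sum_\omega\E\|Y_\omega^*f\|^2\le\rho\sum_t\|\Pi_tf\|^2\le\rho\|f\|^2$.

For the second variance, note that the ends of $\omega$ at any step $t\ge t_0$ lie in its support at step $t_0$. Since the projections $\Pi_t$ are mutually orthogonal,
\[
\|Y_\omega f\|^2=\sum\nolimits_t'c_t^2\,\|\Pi_t\chi_t\|^2\langle\chi_t,f\rangle^2\le\osc_{t_0}(f,\omega)^2\sum\nolimits_t'\frac{\tau}{j_t}\,c_t .
\]
The mean of the last sum over $z(\omega)$ is at most $\rho\sigma/(\gamma J)$. By Lemma~\ref{lem:maximal},
\[
\sum_\omega\E\|Y_\omega f\|^2\le\rho\sum_\sigma\sigma m\,\E_\sigma\osc_{t_0}(f,\omega)^2=O(\rho\log^2P)\,\|f\|^2 .
\]
So matrix Bernstein applies with $a,\nu=\Ot(1/\gamma)$. For a large enough $\gamma=\Ot(\delta^{-2})$ it gives $\|\Delta-\E\Delta\|\le\delta/4$ w.h.p. A union bound over the $O(m^2)$ pairs $(t_0,t_1)$ completes the proof.
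\end{proof}

\subsection{Fully dynamic solver}\label{sec:final}

We now apply Lemma~\ref{lem:reduction} repeatedly, each time with the scheme of Lemma~\ref{lem:scheme}.

\begin{theorem}\label{thm:tradeoff}
For every integer $1\le i\le\log_2n$, the queries of Corollary~\ref{cor:main} can be supported, with the same guarantees, in amortized time $n^{O(1/i)}\cdot(\epsilon^{-1}\log n)^{O(i)}$ per update and query.
\end{theorem}

\begin{proof}
The input has type $(m_0,U_0,W_0)$, where all three values are $n^{O(1)}$. If $b=0$ we answer all queries with zero. Otherwise $\|x^*\|_G^2\ge\|b\|_2^2/\|L_G\|\ge N_0^2$ for some $N_0=n^{-O(1)}\le1$. Let $C$ be the constant of Lemma~\ref{lem:reduction}, and put $\delta=\epsilon/(10Ci)$ and $\zeta=\epsilon N_0/(10C^i)$.

Take $\log P=\Theta(\log^3n)$. Then the factor in Lemma~\ref{lem:reduction} is $\beta=(\epsilon^{-1}\log n)^{O(1)}$. Put $K=2\beta m_0^{1/i}$. As long as $m_j\ge16K^2$, define
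\[
\ell_j=\lceil m_j/K\rceil\qquad\text{and}\qquad m_{j+1}=\beta\ell_j\le m_j/m_0^{1/i}.
\]
This stops at some level $j^*\le i$. At a level $j<j^*$ we use Lemma~\ref{lem:scheme}, with size parameter the least power of two that is at least $4m_j+1$. This is at most $16m_j\le\ell_j^2$, so the lemma applies and gives $T_{\mathcal A}=m_j\poly(K)$.

The types of successive levels satisfy $U_{j+1}=U_j\cdot n^{O(1)}$ and $W_{j+1}=W_j\cdot(nU_j)^{O(1)}$. Hence $\log U_j=O(\log^2n)$ and $\log W_j=O(\log^3n)$. The number of operations over all levels is $n^{O(1)}\cdot O(\beta)^i=2^{O(\log^2n)}$. So our choice of $P$ is valid. Every copy of every structure receives operations that are independent of its own random choices. By a union bound, w.h.p.\ all of them succeed.

We construct the solvers by downward induction on $j$. At level $j^*$ we solve the system exactly by Gaussian elimination once per epoch, so the amortized time is $t_{j^*}=\poly(K)$. This is a $(0,\zeta)$-solver. Lemma~\ref{lem:reduction} then gives a $((j^*-j)C\delta,\,C^{j^*-j}\zeta)$-solver at level $j$, with amortized time
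\[
t_j\le\poly(K)+O(\beta)\cdot t_{j+1}.
\]
Thus $t_0=O(\beta)^i\poly(K)=n^{O(1/i)}(\epsilon^{-1}\log n)^{O(i)}$. The error at level $0$ is at most $\frac{\epsilon}{10}(\|x^*\|_G+N_0)\le\frac\epsilon5\|x^*\|_G$. This is the required bound for the potentials, and squaring the reported norm gives the energy up to a factor $1\pm\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Apply Theorem~\ref{thm:tradeoff} with $i=\big\lceil\sqrt{\log n/\log(\epsilon^{-1}\log n)}\,\big\rceil$.
\end{proof}

A symmetric matrix $M$ is \emph{diagonally dominant} if every excess $d_u=M_{uu}-\sum_{v\ne u}|M_{uv}|$ is nonnegative. Gremban's reduction~\cite{Gre96} from such matrices to Laplacians is local, so it also works dynamically.

\begin{corollary}\label{cor:sdd}
The guarantees of Corollary~\ref{cor:main} hold, in the norm $\|\cdot\|_M$, for symmetric diagonally dominant systems $Mx=b$ whose off-diagonal entries, excesses and demands are polynomially bounded. An update changes one of these values.
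\end{corollary}

\begin{proof}
Create two vertices $u,u'$ for each index $u$. A negative entry $M_{uv}$ gives edges $uv$ and $u'v'$, and a positive off-diagonal entry gives edges $uv'$ and $u'v$, each of weight $|M_{uv}|$. A positive excess gives an edge $uu'$ of weight $d_u/2$. The Laplacian of this graph maps $(x,-x)$ to $(Mx,-Mx)$, and an update changes at most two edges or two demands.

Run the solver with demand $(b,-b)$, report $(\tilde x(u)-\tilde x(u'))/2$ for index $u$, and halve the reported energy. Exchanging the two copies is an automorphism of the graph. So taking the antisymmetric part does not increase the error in the energy norm.
\end{proof}

\end{document}
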